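# The Hölder equivalence problem for the Heisenberg group: the threshold is 2/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a locally $\alpha$-Hölder homeomorphism from $\mathbb R^3$ onto the sub-Riemannian Heisenberg group exists if and only if $\alpha<2/3$. The same threshold holds for embedded discs. This solves Gromov's Hölder equivalence problem for the first Heisenberg group and disproves his conjecture that the threshold is $1/2$. We also obtain every exponent below $2/3$ for all higher Heisenberg groups, and an exponent above $1/s$ for every Carnot group of step $s\ge2$.

## 1. Introduction

Let $G$ be a Carnot group of dimension $d$ and step $s$, with Carnot–Carathéodory metric $d_c$. Gromov's *Hölder equivalence problem* [G, §0.5] asks for which $\alpha$ there is an $\alpha$-Hölder homeomorphism from an open subset of $\mathbb R^d$ onto an open subset of $(G,d_c)$. Write $\alpha(G)$ for the supremum of these exponents. Smooth charts give $\alpha(G)\ge1/s$. The central examples are the Heisenberg groups $\mathbb H^n$, of dimension $2n+1$ and step $2$.

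### Previous results

* Gromov [G, 3.1.A] proved that an $\alpha$-Hölder embedding of $\mathbb R^k$ in $\mathbb H^n$, with $k>n$, has $\alpha\le\frac{n+1}{n+2}$. Thus $\frac12\le\alpha(\mathbb H^1)\le\frac23$. He conjectured that $\frac12$ is optimal, both for homeomorphisms and for embedded surfaces (see [P], [HS]). Balogh, Kozhevnikov and Pansu [BKP] expected $\alpha(G)=\frac12$ for all groups of step two.
* Züst [Z] showed that for $\alpha>2/3$ every $\alpha$-Hölder map from a disc to $\mathbb H^1$ factors through a tree. Wenger and Young [WY] showed that this fails for $\alpha<2/3$. They also built proper degree-one maps $\mathbb R^3\to\mathbb H^1$ with exponents approaching $2/3$. Their maps are far from injective.
* Schikorra [Sc] recently constructed, for $n\ge3$, embeddings of the $(n+1)$-ball in $\mathbb H^n$ with some exponent above $1/2$. His appendix discusses an approach, described there as unverified, to discs in $\mathbb H^1$ with some exponent above $1/2$.

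To my knowledge, no homeomorphism with exponent above $1/2$ was known for any $\mathbb H^n$. For $\mathbb H^1$ the question was open for every $\alpha\in(1/2,2/3]$.

### New results

Let $D\subset\mathbb R^2$ be the closed unit disc.

**Main Theorem.** *For $0<\alpha\le1$ the following are equivalent:*

1. $\alpha<2/3$;
2. *there is a locally $\alpha$-Hölder homeomorphism $\mathbb R^3\to(\mathbb H^1,d_c)$;*
3. *there is an $\alpha$-Hölder embedding $D\to(\mathbb H^1,d_c)$.*

The implication (2)⇒(3) is restriction. The implications (1)⇒(2) and (3)⇒(1) follow from Theorems A and B below. We write $d_R$ for a left-invariant Riemannian distance, which is locally bi-Lipschitz to the Euclidean one.

**Theorem A.** *Let $n\ge1$ and $0<\alpha<2/3$. There are a homeomorphism $h:\mathbb H^n\to\mathbb H^n$ and constants $C,\kappa$ such that*
$$C^{-1}d_R(p,q)^{\kappa}\le d_c(h(p),h(q))\le C\,d_R(p,q)^\alpha\qquad\text{whenever } d_R(p,q)\le1 .$$
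*One can take $h$ arbitrarily uniformly close to the identity.*

**Theorem B.** *If $f:D\to(\mathbb H^1,d_c)$ is $\frac23$-Hölder, then $U\setminus f(D)$ is connected for every open Euclidean ball $U\subset\mathbb H^1=\mathbb R^3$. In particular, $f$ is not injective.*

**Theorem C.** *For every Carnot group $G$ of dimension $d$ and step $s\ge2$, there is a locally $\alpha$-Hölder homeomorphism $\mathbb R^d\to(G,d_c)$ with $\alpha>1/s$.*

For $n\ge2$ we do not determine $\alpha(\mathbb H^n)$. Theorem A and Gromov's bound place it in $[\frac23,\frac{n+1}{n+2}]$.

### Method and credit

Our scheme resembles Bonk and Kleiner's construction of quasi-arcs in boundaries of hyperbolic groups [BK]. They first use compactness and self-similarity to prove a uniform statement about one change of scale: any two points are joined by a chain of boundedly many steps, each at most half their distance. They then iterate this statement through all scales, and use a theorem of Tukia to obtain an embedded arc.

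The group $\mathbb H^n$ is the boundary of complex hyperbolic space minus a point. We work with the whole space instead of a single curve. Our one-scale statement is the existence of a $\Lambda$-Lipschitz diffeomorphism $F$ at bounded distance from the dilation $\delta_M$. The map $\delta_M^{-1}\circ F$ turns all unit segments simultaneously into chains of about $\Lambda$ steps of size $O(1/M)$, and iteration gives the exponent $\log M/\log\Lambda$.

Wenger and Young [WY] also control Hölder exponents by the growth of Lipschitz constants under iteration. To obtain injectivity we make $F$ expanding and use Shub's conjugacy argument [Sh] in place of Tukia's theorem.

The main new point is that $\Lambda$ can be lowered from $M^2$ to $M^{3/2+\varepsilon}$. We take $F=\delta_M\circ\psi$, where $\psi$ makes the vertical direction almost horizontal everywhere. In the horizontal–vertical splitting, the blocks of $DF$ then have sizes roughly at most
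$$\begin{pmatrix}M&M\\ M^2&M^{3/2}\end{pmatrix},$$
and this matrix has spectral radius $O(M^{3/2})$.

The construction of $\psi$ uses two standard devices: the interpolation used to prove uniqueness of collars, and the cutting off of contact Hamiltonians. Theorem B is a blow-up argument based on the structure theorem of Franchi, Serapioni and Serra Cassano [FSS]. Theorem C uses spirals in the manner of Nash [N].

### Notation

Fix an inner product on the Lie algebra $\mathfrak g=V_1\oplus\dots\oplus V_s$ that makes the layers orthogonal. It defines proper left-invariant metrics $d_R\le d_c$, both inducing the manifold topology. We identify tangent spaces with $\mathfrak g$ by left translation, and $\|Df\|$ denotes the supremum of the operator norm of the derivative. The dilation $\delta_r$ multiplies $d_c$ by $r$, and $D\delta_r=r^i$ on $V_i$. A map $\psi$ has *bounded displacement* if $\sup_p d_c(\psi(p),p)<\infty$.

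We realize $\mathbb H^n$ as $\mathbb R^n\times\mathbb R^n\times\mathbb R$ with product
$$(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+x\cdot y').$$
The left-invariant fields $X_i=\partial_{x_i}$, $Y_i=\partial_{y_i}+x_i\partial_z$ and $Z=\partial_z$ are taken to be orthonormal. The horizontal distribution is the kernel of $\theta=dz-\sum x_i\,dy_i$. A diffeomorphism is *contact* if it preserves this distribution.

## 2. From one scale to all scales

**Lemma 1.** *Let $G$ be a Carnot group, $F:G\to G$ a diffeomorphism, and $M,\Lambda>1$. Suppose that:*

* (a) $\sup_p d_c(F(p),\delta_M p)<\infty$;
* (b) *for some norm $|\cdot|_*$ on $\mathfrak g$, we have $|DF(p)v|_*\le\Lambda|v|_*$ for all $p,v$;*
* (c) $\|D(F^{-1})\|\le1/2$.

*Put $\alpha=\log M/\log\Lambda$ and $\kappa=\log_2M$. Then $\delta_M^{-k}\circ F^k$ converges uniformly to a homeomorphism $h:G\to G$ of bounded displacement. Moreover,*
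$$d_c(h(p),h(q))\le C\,d_R(p,q)^\alpha\quad\text{if } d_R(p,q)\le1,$$
$$d_c(h(p),h(q))\ge C^{-1}\min\{1,d_R(p,q)\}^\kappa\quad\text{for all } p,q .$$

*Proof.* Let $h_k=\delta_M^{-k}\circ F^k$. Then
$$d_c(h_{k+1}(p),h_k(p))=M^{-k-1}d_c\big(F(F^kp),\delta_M(F^kp)\big).$$
By (a), the maps $h_k$ converge uniformly to a continuous map $h$, with $d_c(h(p),h_k(p))\le C_1M^{-k}$ for all $k\ge0$. In particular $h$ has bounded displacement, and
$$\big|M^kd_c(h(p),h(q))-d_c(F^kp,F^kq)\big|\le2C_1. \tag{1}$$

Suppose that $\Lambda^{-k-1}<d_R(p,q)\le\Lambda^{-k}$. By (b) and equivalence of norms, $d_R(F^kp,F^kq)$ is bounded independently of $k,p,q$. By left invariance and properness, so is $d_c(F^kp,F^kq)$. Hence (1) gives
$$d_c(h(p),h(q))\le C_2M^{-k}\le C_2M\,d_R(p,q)^\alpha.$$

For $p\ne q$, take the least $k\ge0$ with $2^kd_R(p,q)\ge2C_1+1$. By (c),
$$d_c(F^kp,F^kq)\ge d_R(F^kp,F^kq)\ge2C_1+1.$$
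Now (1) gives $d_c(h(p),h(q))\ge M^{-k}$, which implies the lower bound.

Thus $h$ is injective, and it is open by invariance of domain. It is proper because its displacement is bounded, so its image is also closed. Hence $h$ is a homeomorphism onto $G$. ∎

## 3. Making the vertical direction almost horizontal

This section proves the following statement.

**Proposition 2.** *There are diffeomorphisms $\psi_t$ of $\mathbb H^n$, $t\ge0$, each of bounded displacement, with the following property. For every $\varepsilon>0$ there is $C$ such that, for all $t\ge0$,*
$$\|D\psi_t\|\le Ce^{\varepsilon t},\qquad \|D(\psi_t^{-1})\|\le Ce^{(2+\varepsilon)t},\qquad \sup|\theta(D\psi_t\,Z)|\le Ce^{(-2+\varepsilon)t}.$$

We will cover a compact quotient of $\mathbb H^n$ by boxes. One fixed diffeomorphism makes $Z$ exactly horizontal near the faces of the boxes. Contact maps then shrink everything else, while keeping horizontal vectors horizontal.

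### 3.1. Turning a vector field near walls

Let $Z,X$ be smooth vector fields on a closed $d$-manifold $N$. Call a compact set $S\subset N$ a *wall* if it lies in a chart with coordinates $(w,u)\in\mathbb R^{d-1}\times\mathbb R$ such that
$$u=0,\qquad Zu>0,\qquad Xu>0\qquad\text{on } S .$$
Different walls may intersect arbitrarily.

**Lemma 3.** *Given walls $S_1,\dots,S_k$, there is a diffeomorphism $\sigma$ of $N$, homotopic to the identity, such that $\sigma_*Z=X$ on a neighbourhood of $\bigcup S_i$.*

*Proof.* Let $u_i$ be the coordinate defining $S_i$. Suppose inductively that we have a diffeomorphism $\sigma$, homotopic to the identity, such that $U=\sigma_*Z$ satisfies
$$U=X\ \text{ near } K=S_1\cup\dots\cup S_{j-1},\qquad Uu_i>0\ \text{ on } S_i\ \text{ for every } i .$$
For $j=1$ the identity will do.

Work in the chart $(w,u)$ of $S_j$. Choose a smooth function $a(w)\in[0,1]$ that equals $1$ near $S_j$, such that $Q=\operatorname{supp}a\times\{0\}$ is a compact subset of the chart on which $Uu>0$ and $Xu>0$. Let $\Phi_U,\Phi_X$ be the flows of $U,X$. The formula
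$$\Theta\big(\Phi_U^r(w,0)\big)=\Phi_X^r(w,0)\qquad(|r|\text{ small})$$
defines a diffeomorphism between neighbourhoods of $Q$. It is the identity on $\{u=0\}$, and $\Theta_*U=X$.

For small $\eta>0$, choose a smooth function $b_\eta(u)\in[0,1]$ that is supported in $(-\eta,\eta)$, equals $1$ near $0$, and satisfies $|u\,b_\eta'(u)|\le\eta$. A cutoff that varies slowly as a function of $\log|u|$ has these properties. Set
$$\chi=a(w)b_\eta(u),\qquad \Theta_\eta=\mathrm{id}+\chi\,(\Theta-\mathrm{id}),$$
and extend $\Theta_\eta$ by the identity. Since $\Theta-\mathrm{id}=O(|u|)$, on $\operatorname{supp}\chi$ we have
$$\Theta_\eta-\mathrm{id}=O(\eta),\qquad D\Theta_\eta=(1-\chi)I+\chi\,D\Theta(w,0)+O(\eta). \tag{2}$$

The map $D\Theta(w,0)$ is the identity on the hyperplane $\{u=0\}$ and acts on the quotient line by $Xu/Uu>0$. Therefore
$$\det D\Theta_\eta=1-\chi+\chi\,\frac{Xu}{Uu}(w,0)+O(\eta)>0$$
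for small $\eta$. So $\Theta_\eta$ is a proper local diffeomorphism of $\mathbb R^d$, hence a diffeomorphism. It is compactly supported in the chart and uniformly close to the identity. It therefore defines a diffeomorphism of $N$ homotopic to the identity.

Let $U'=(\Theta_\eta)_*U$. We check the inductive conditions for small $\eta$.

* Near $S_j$ we have $\Theta_\eta=\Theta$, and $\Theta$ fixes $S_j$. Thus $U'=X$ near $S_j$.
* Since $U=X$ near $K$, the map $\Theta$ is the identity on an open neighbourhood $O$ of $K\cap Q$. The compact set $K\setminus O$ misses $Q$, so it misses $\operatorname{supp}\chi$ for small $\eta$. Thus $\Theta_\eta$ is the identity near $K$, and $U'=X$ there.
* By (2), $U'(q)$ is within $O(\eta)$ of the segment from $U(q)$ to $X(q)$, uniformly in $q$. Both $Uu_i$ and $Xu_i$ are positive on the compact set $S_i$, so $U'u_i>0$ there.

Replacing $\sigma$ by $\Theta_\eta\circ\sigma$ completes the induction. ∎

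### 3.2. Contracting a box by contact maps

We need a box whose faces are walls and which is star-shaped under dilations. Let $\xi_2,\dots,\xi_{2n}$ be the coordinates of $\mathbb H^n$ other than $x_1$ and $z$. Define
$$\ell_0=x_1+z,\qquad \ell_1=x_1+4z,\qquad \ell_i=\xi_i+x_1+z\quad(2\le i\le2n).$$
These forms are linear coordinates on $\mathbb R^{2n+1}$, and
$$X_1\ell_i>0,\qquad Z\ell_i>0\qquad\text{for every } i. \tag{3}$$
Put $B(\rho)=\{\max_i|\ell_i|\le\rho\}$ and $B=B(1)$.

The flow $\delta_{e^{-t}}$ is generated by
$$V=-\sum_i(x_i\partial_{x_i}+y_i\partial_{y_i})-2z\,\partial_z.$$
We have $V\ell_i=-(\ell_i+z)$ for $i\ne1$, and $V\ell_1=-(7\ell_1-4\ell_0)/3$. On $B$ we also have $|z|=|\ell_1-\ell_0|/3\le2/3$. Consequently
$$\ell_i\cdot V\ell_i<0\qquad\text{at points of } B \text{ where } |\ell_i|>2/3. \tag{4}$$

**Lemma 4.** *Let $Q\subset\operatorname{int}B$ be compact. There is a flow $g^t$ of contact diffeomorphisms, supported in a compact subset of $\operatorname{int}B$, such that $g^t=\delta_{e^{-t}}$ near $Q$ for all $t\ge0$. Moreover, for every $\varepsilon>0$ and every neighbourhood $O$ of $0$, there is $C$ such that for all $t\ge0$ and all $p,v$,*
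$$C^{-1}e^{-(2+\varepsilon)t}|v|\le|Dg^t(p)v|\le Ce^{\varepsilon t}|v|, \tag{5}$$
$$|Dg^t(p)v|\ge C^{-1}e^{-\varepsilon t}|v|\qquad\text{if } g^t(p)\notin O. \tag{6}$$

*Proof.* **Construction.** Choose $2/3<\rho<\rho'<1$ with $Q\subset\operatorname{int}B(\rho)$. Let $\beta$ be a smooth even function that equals $1$ on $[0,\rho]$, equals $0$ on $[\rho',\infty)$, and has $\beta'<0$ on $(\rho,\rho')$. Put $\chi=\prod_i\beta(\ell_i)$. Then $\{\chi=1\}=B(\rho)$, and (4) gives $V\chi>0$ wherever $0<\chi<1$.

Define
$$J=\sum_i\big((Y_i\chi)X_i-(X_i\chi)Y_i\big),\qquad W=\chi V+\theta(V)\,J,$$
and let $g^t$ be the flow of $W$. It is supported in $B(\rho')$. We have $\mathcal L_V\theta=-2\theta$, $\theta(J)=0$ and $\iota_Jd\theta=-d\chi+(Z\chi)\theta$. Hence
$$\mathcal L_W\theta=\big(-2\chi+\theta(V)\,Z\chi\big)\theta,$$
so $g^t$ is contact.

On $B(\rho)$ we have $W=V$, and $B(\rho)$ is forward invariant by (4). Thus $g^t=\delta_{e^{-t}}$ on $B(\rho)$ for $t\ge0$. Since $J\chi=0$, we also have
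$$W\chi=\chi\,V\chi\ge0,\quad\text{with strict inequality where } 0<\chi<1. \tag{7}$$

**Estimates.** It suffices to treat orbits in the compact set $B$, so we may use Euclidean norms and derivatives. Assume $\varepsilon<1$.

Each of the sets $\{\chi=0\}$ and $\{\chi=1\}$ is the closure of its interior. Hence $DW=0$ on the first set, and
$$DW=DV=-\operatorname{diag}(1,\dots,1,2)$$
on the second. Also $\langle V(p),p\rangle\le-|p|^2$, and $W=V$ on the neighbourhood $B(\rho)$ of $0$. By compactness there is $\gamma\in(0,1/2)$ such that:

* on $A_0=B\cap\{\chi<\gamma\}$, we have $\|DW\|\le\varepsilon$;
* on $A_1=\{\chi>1-\gamma\}$, we have $\|DW-DV\|\le\varepsilon$ and $\langle W(p),p\rangle\le-|p|^2/2$.

By (7), $\chi$ is nondecreasing along orbits, and $W\chi$ has a positive minimum on $\{\gamma\le\chi\le1-\gamma\}$. So an orbit spends a uniformly bounded time outside $A_0\cup A_1$, and it never leaves $A_1$ once it has entered.

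Let $v(t)=Dg^t(p)v$ with $v\neq0$, so that $\dot v=DW\,v$. The derivative of $\log|v(t)|$ lies in $[-\varepsilon,\varepsilon]$ while the orbit is in $A_0$, lies in $[-2-\varepsilon,0]$ while it is in $A_1$, and is bounded everywhere. If $t_1\le t$ is the time spent in $A_1$ during $[0,t]$, we obtain
$$C^{-1}e^{-\varepsilon t-2t_1}|v|\le|v(t)|\le Ce^{\varepsilon t}|v| .$$
This proves (5).

The inequality for $\langle W(p),p\rangle$ gives $|g^t(p)|\le Ce^{-t_1/2}$. If $g^t(p)\notin O$, this bounds $t_1$ independently of $p$ and $t$, and (6) follows. ∎

### 3.3. Proof of Proposition 2

Let $\Gamma=\mathbb Z^{2n+1}\subset\mathbb H^n$ and $N=\Gamma\backslash\mathbb H^n$. The form $\theta$, the left-invariant fields and the Riemannian metric descend to the compact manifold $N$.

**The boxes.** A nontrivial element of $\Gamma$ is either central or has a nonzero integer $(x,y)$-part. So the conjugates of all such elements avoid a fixed neighbourhood of the identity. We can therefore fix $r>0$ such that
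$$\varphi_c(p)=\Gamma c\,\delta_r(p)$$
is injective on $B(2)$ for every $c\in\mathbb H^n$. This chart satisfies $\varphi_c^*\theta=r^2\theta$ and sends $X_1,Z$ to $rX_1,r^2Z$. Call $\varphi_c(B)$ a box with centre $\Gamma c$. By (3), its closed faces are walls for the pair $Z,X_1$.

Choose boxes $B_1,B_2,\dots$ successively, each centred at a point outside all the earlier closed boxes. Every box contains a ball of a fixed radius about its centre. The process therefore stops, with $N=B_1\cup\dots\cup B_m$. Choose an open neighbourhood $O_j$ of the centre of $B_j$ such that
$$O_j\cap B_i=\emptyset\qquad\text{for } i<j. \tag{8}$$

**The maps.** Apply Lemma 3 to all faces of all the boxes. We obtain a diffeomorphism $\sigma$ and an open set $\Omega\supset\bigcup_j\partial B_j$ on which $\sigma_*Z=X_1$.

The set $Q_j=B_j\setminus\Omega$ is a compact subset of $\operatorname{int}B_j$. Apply Lemma 4 to it in the chart of $B_j$, and extend the resulting flow by the identity to a contact flow $g_j^t$ on $N$. Define
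$$g_t=g_1^t\circ g_2^t\circ\dots\circ g_m^t,\qquad \psi_t=g_t\circ\sigma .$$
None of these choices depends on $\varepsilon$.

**The derivative.** By (5), $\|D\psi_t\|\le Ce^{m\varepsilon t}$.

**The vertical component.** Write $g_t^*\theta=\lambda_t\theta$. For $p\in N$ and $q=\sigma(p)$,
$$\theta(D\psi_t(p)Z)=\lambda_t(q)\,\theta\big((\sigma_*Z)(q)\big).$$
If $q\in\Omega$, this is zero.

Otherwise, let $j$ be the largest index with $q\in B_j$. The maps $g_m^t,\dots,g_{j+1}^t$ fix $q$, and $q\in Q_j$. So $g_j^t$ contributes the factor $e^{-2t}$ to $\lambda_t(q)$. Every other $g_i^t$ contributes a factor $\theta(Dg_i^tZ)$, of absolute value at most $Ce^{\varepsilon t}$. In both cases,
$$|\theta(D\psi_t(p)Z)|\le Ce^{(-2+m\varepsilon)t}.$$

**The inverse derivative.** Follow a point through $g_m^t,g_{m-1}^t,\dots,g_1^t$. If it lies in $O_j$ just after $g_j^t$ is applied, then by (8) all the remaining maps are the identity near it. Thus, with at most one exception, each factor of $Dg_t$ either satisfies (6) or is the identity. Applying (5) to the exceptional factor gives
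$$\|D(\psi_t^{-1})\|\le Ce^{(2+m\varepsilon)t}.$$

Replacing $\varepsilon$ by $\varepsilon/m$ gives the three required estimates on $N$.

Finally, $\psi_t$ is homotopic to the identity, so it lifts to a diffeomorphism of $\mathbb H^n$ that commutes with $\Gamma$. The lift satisfies the same estimates. Its displacement is a continuous $\Gamma$-invariant function, hence bounded. ∎

## 4. Proof of Theorem A

Choose $\varepsilon\in(0,1)$ with $4/(6+\varepsilon)>\alpha$, and let $C$ be the constant of Proposition 2. For large $t$ put
$$M=e^{4t},\qquad F=\delta_M\circ\psi_t,\qquad A=Ce^{\varepsilon t}.$$
We check the hypotheses of Lemma 1. Condition (a) holds because $\psi_t$ has bounded displacement. Condition (c) holds for large $t$, because
$$\|D(F^{-1})\|\le Ce^{(2+\varepsilon)t}e^{-4t}.$$

For (b), write $v=v_H+\theta(v)Z$ with $v_H$ horizontal, and define
$$|v|_*=\max\{|v_H|,\ e^{-2t}|\theta(v)|\}.$$
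Suppose that $|v|_*\le1$. The dilation $\delta_M$ multiplies horizontal vectors by $e^{4t}$ and $Z$ by $e^{8t}$. Proposition 2 therefore gives
$$|(DF\,v)_H|\le e^{4t}A(1+e^{2t})\le2Ae^{6t}$$
and
$$e^{-2t}|\theta(DF\,v)|\le e^{6t}\Big(|\theta(D\psi_t\,v_H)|+e^{2t}|\theta(D\psi_t\,Z)|\Big)\le2Ae^{6t}.$$
So (b) holds with $\Lambda=2Ce^{(6+\varepsilon)t}$. For large $t$,
$$\frac{\log M}{\log\Lambda}=\frac{4t}{(6+\varepsilon)t+\log(2C)}>\alpha.$$
Lemma 1 now provides $h$.

Replacing $h$ by $\delta_r\circ h\circ\delta_{1/r}$ multiplies its displacement by $r$. Since $\delta_{1/r}$ is bi-Lipschitz for $d_R$, this changes only the constant in the Hölder estimates. ∎

## 5. The endpoint: proof of Theorem B

In this section $n=1$, and $\mathcal H^3$ is Hausdorff measure for $d_c$. A measurable set $E$ has *finite perimeter* if the distributions $X_1\mathbf 1_E$ and $Y_1\mathbf 1_E$ are finite measures. Its perimeter measure $|\partial E|$ is the total variation of this pair. Put $T_{p,r}(q)=\delta_{1/r}(p^{-1}q)$. A *vertical plane* is a subgroup $\exp(\operatorname{span}\{v,Z\})$ with $v\ne0$ horizontal.

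**Structure theorem** ([FSS, Theorems 4.1 and 7.1]). *If $E\subset\mathbb H^1$ has finite perimeter, then $|\partial E|\le C\,\mathcal H^3$. For $|\partial E|$-almost every $p$, the measures $r^{-3}(T_{p,r})_\#|\partial E|$ converge weakly, as $r\to0$, to a Haar measure on a vertical plane.*

In [FSS] the blow-up is stated as convergence of the rescaled sets to a vertical half-space, together with convergence of their perimeters in balls about the origin. Weak convergence of the measures follows by lower semicontinuity.

Let $f:D\to\mathbb H^1$ be $\frac23$-Hölder and put $S=f(D)$. For $A\subset D$ we have $\operatorname{diam}(f(A))^3\le C\operatorname{diam}(A)^2$. Hence
$$\mathcal H^3(f(A))\le C\,|A|\qquad\text{for compact } A\subset D, \tag{9}$$
where $|A|$ is area. Suppose that $U\setminus S$ is disconnected for some open Euclidean ball $U$, and let $E$ be one of its components.

**Step 1: $E$ has finite perimeter.** The boundary of $E$ lies in $S\cup\partial U$. This compact set has finite $\mathcal H^3$ measure, by (9) and because $\partial U$ is a smooth surface. For each $\eta>0$, cover it by finitely many open $d_c$-balls $\Delta_i$ with radii $r_i<\eta$ and $\sum r_i^3\le C$. Put
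$$\phi=\min_i\min\{1,\ d_c(\cdot,\Delta_i)/r_i\}.$$
The function $\phi\mathbf 1_E$ is $d_c$-Lipschitz. Balls of radius $r$ have volume $cr^4$, so its horizontal gradient has $L^1$ norm at most $C\sum r_i^3\le C$. It differs from $\mathbf 1_E$ on a set of volume at most $C\sum r_i^4\le C\eta$. Letting $\eta\to0$ shows that $E$ has finite perimeter.

Let $\nu$ be the restriction of $|\partial E|$ to $U$. It is concentrated on $S$. It is also nonzero. Otherwise $X_1$, $Y_1$ and $Z=[X_1,Y_1]$ would all annihilate $\mathbf 1_E$ in $U$, making it almost everywhere constant there. This is impossible, since both $E$ and $U\setminus E$ contain nonempty open sets.

**Step 2: lifting the measure.** Let $\tau:S\to D$ be a Borel right inverse of $f$, for example the lexicographically least preimage. Put $\mu=\tau_\#\nu$, so that $f_\#\mu=\nu$. For compact $A\subset D$, the structure theorem and (9) give
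$$\mu(A)\le\nu(f(A))\le C|A| .$$
Thus $\mu$ has a bounded density $\varrho$ with respect to area.

For $\mu$-almost every $a\in D$, the following all hold:

* $a$ is an interior point of $D$ and a Lebesgue point of $\varrho$;
* $\varrho(a)>0$;
* the blow-up of $|\partial E|$ at $p=f(a)$ is a Haar measure $\omega$ on a vertical plane $\Pi$.

Fix such a point $a$.

**Step 3: blowing up.** For small $r$ define
$$f_r(\xi)=T_{p,r}\big(f(a+r^{3/2}\xi)\big),\qquad \xi\in D .$$
These maps are uniformly $\frac23$-Hölder and send $0$ to the identity. Along a sequence $r\to0$ they converge uniformly to a $\frac23$-Hölder map $f_0$.

For every nonnegative $\varphi\in C_c(\mathbb H^1)$, a change of variables and the inequality $f_\#\mu\le|\partial E|$ give
$$\int_D\varphi(f_r(\xi))\,\varrho(a+r^{3/2}\xi)\,d\xi\le r^{-3}\int\varphi\circ T_{p,r}\;d|\partial E| .$$
Since $a$ is a Lebesgue point, we may pass to the limit and obtain
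$$\varrho(a)\,(f_0)_\#(d\xi)\le\omega. \tag{10}$$
In particular, the relatively open set $f_0^{-1}(\mathbb H^1\setminus\Pi)\subset D$ has area zero. It is therefore empty, and $f_0(D)\subset\Pi$.

Write $\Pi=\exp(\operatorname{span}\{v,Z\})$ and $f_0=\exp(bv+\zeta Z)$, where $b,\zeta$ are real functions on $D$. The group $\Pi$ is abelian, so homogeneity of $d_c$ gives
$$|\zeta(\xi)-\zeta(\xi')|\le C\,d_c(f_0(\xi),f_0(\xi'))^2\le C|\xi-\xi'|^{4/3}.$$
Hence $\zeta$ is constant. So $f_0(D)$ lies in a line of $\Pi$, which is $\omega$-null. This contradicts (10) and proves that $U\setminus S$ is connected.

**Step 4: $f$ is not injective.** Suppose it were. Take an open Euclidean ball $U$ about $f(0)$ that misses $f(\partial D)$. Then $S\cap U$ is a nonempty surface without boundary, closed in $U\cong\mathbb R^3$. Alexander duality gives
$$\widetilde H_0(U\setminus S;\mathbb Z/2)\cong H^2_c(S\cap U;\mathbb Z/2)\ne0.$$
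So $U\setminus S$ is disconnected, a contradiction. ∎

This completes the proof of the Main Theorem.

## 6. All Carnot groups: proof of Theorem C

Let $P:\mathfrak g\to V_s$ be the orthogonal projection. The layer $V_s$ is central.

**Lemma 5.** *Let $e\in V_s$ be a unit vector. For small $\varepsilon>0$ there is a diffeomorphism $\psi$ of $G$, of bounded displacement, such that uniformly on $G$*
$$D\psi=I+O(\varepsilon),\qquad P\,D\psi\,\zeta=\zeta-\tfrac{\varepsilon^2}{2}\langle\zeta,e\rangle e+O(\varepsilon^3|\zeta|)\quad(\zeta\in V_s).$$

*Proof.* All derivatives below are left-invariant. Write $e=\sum_{j=1}^k[A_j,B_j]$ with $A_j\in V_1$ and $B_j\in V_{s-1}$.

Choose points $p_i\in G$ whose images form a maximal $1$-separated set in $G/\exp V_s$, for a left-invariant Riemannian metric. Translating one bump function and normalizing, we get smooth functions $\chi_i$ on this quotient with $\sum\chi_i^2=1$. They are supported in the $2$-balls about these images and have uniformly bounded derivatives of each order. Regard them as functions on $G$.

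Each support meets boundedly many others. We can therefore choose uniformly bounded positive integers $\omega_{ij}$ such that $\omega_{ij}\ne\omega_{i'j'}$ whenever $(i,j)\ne(i',j')$ and the supports of $\chi_i$ and $\chi_{i'}$ meet.

Put $t_i(p)=\langle\log(p_i^{-1}p),e\rangle$. Then $t_i(p\exp\zeta)=t_i(p)+\langle\zeta,e\rangle$ for $\zeta\in V_s$. So the derivatives of $t_i$ of each positive order descend to the quotient, and they are bounded on $\operatorname{supp}\chi_i$ uniformly in $i$. Define
$$u=\sum_{i,j}\chi_i\,\omega_{ij}^{-1/2}\big(A_j\cos(\omega_{ij}t_i)+B_j\sin(\omega_{ij}t_i)\big).$$
This map $G\to\mathfrak g$ is bounded, has bounded derivatives, and satisfies $Pu=0$.

Let a prime denote differentiation along $e$. On each line $r\mapsto p\exp(re)$ the function $u$ is $2\pi$-periodic. Terms with different frequencies are orthogonal, so the mean of $[u,u']$ over a period is
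$$\sum_{i,j}\chi_i^2\,[A_j,B_j]=e .$$
Thus $\phi=P[u,u']-e$ has mean zero on each such line. Define $w:G\to V_s$ by
$$w(p)=\frac1{2\pi}\int_0^{2\pi}r\,\phi(p\exp(re))\,dr .$$
Then $w$ and its derivatives are bounded, and integration by parts gives $w'=\phi$. For $\zeta\in V_s$ we have $du(\zeta)=\langle\zeta,e\rangle u'$ and $dw(\zeta)=\langle\zeta,e\rangle w'$.

Set $a=\varepsilon u+\frac{\varepsilon^2}2w$ and $\psi(p)=p\exp a(p)$. This map has bounded displacement. The formula for the derivative of the exponential gives
$$D\psi\,v=\operatorname{Ad}_{\exp(-a)}v+da(v)-\tfrac12[a,da(v)]+O(\varepsilon^3|v|).$$
In particular $D\psi=I+O(\varepsilon)$. So $\psi$ is a proper local diffeomorphism of the simply connected manifold $G$, hence a diffeomorphism. Finally, $\zeta\in V_s$ is central and $Pu'=0$, so
$$P\,D\psi\,\zeta=\zeta+\tfrac{\varepsilon^2}2\langle\zeta,e\rangle\big(w'-P[u,u']\big)+O(\varepsilon^3|\zeta|).$$
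Since $w'-P[u,u']=-e$, the lemma follows. ∎

To prove Theorem C, apply Lemma 5, with the same $\varepsilon$, to each vector of an orthonormal basis $e_1,\dots,e_m$ of $V_s$. Call the resulting maps $\psi_1,\dots,\psi_m$. Consider any product
$$T=(P\,D\psi_m)\cdots(P\,D\psi_1),$$
with the factors evaluated at arbitrary points. Its restriction to $V_s$ is $(1-\varepsilon^2/2)I+O(\varepsilon^3)$. Fix $\varepsilon$ so small that all such products satisfy
$$\|T\|\le2,\qquad \|T|_{V_s}\|\le\gamma:=1-\varepsilon^2/3 .$$
Define $|v|_*=|Pv|+(2/\gamma)|v-Pv|$. Since $T$ takes values in $V_s$, we have $|Tv|_*\le\gamma|v|_*$.

For large $L$ put
$$M=L^m,\qquad F=(\delta_L\circ\psi_m)\circ\dots\circ(\delta_L\circ\psi_1).$$
Each $\psi_i$ has bounded displacement, so condition (a) of Lemma 1 holds. Condition (c) holds for large $L$, since $\|D(F^{-1})\|=O(L^{-m})$.

Because $L^{-s}D\delta_L=P+O(1/L)$, at every point we have $M^{-s}DF=T+O(1/L)$ for a product $T$ as above, with a uniform error. Fix $\gamma'\in(\gamma,1)$. For large $L$, condition (b) then holds with $\Lambda=\gamma'M^s>1$. Lemma 1 gives a homeomorphism with Hölder exponent
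$$\frac{\log M}{s\log M+\log\gamma'}>\frac1s .$$
Composing it with $\exp:\mathfrak g\cong\mathbb R^d\to G$ proves Theorem C. ∎

## References

[BKP] Z. Balogh, A. Kozhevnikov, P. Pansu, *Hölder maps from Euclidean spaces to Carnot groups*, arXiv:2508.16180.

[BK] M. Bonk, B. Kleiner, *Quasi-hyperbolic planes in hyperbolic groups*, Proc. Amer. Math. Soc. 133 (2005); arXiv:math/0301267.

[FSS] B. Franchi, R. Serapioni, F. Serra Cassano, *Rectifiability and perimeter in the Heisenberg group*, Math. Ann. 321 (2001), 479–531.

[G] M. Gromov, *Carnot–Carathéodory spaces seen from within*, in *Sub-Riemannian Geometry*, Progr. Math. 144, Birkhäuser, 1996, 79–323.

[HS] P. Hajłasz, A. Schikorra, *On the Gromov non-embedding theorem*, arXiv:2303.12960.

[N] J. Nash, *$C^1$ isometric imbeddings*, Ann. of Math. 60 (1954), 383–396.

[P] P. Pansu, *On the quasisymmetric Hölder-equivalence problem for Carnot groups*, Ann. Fac. Sci. Toulouse Math. 29 (2020), 951–969.

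[Sc] A. Schikorra, *Hölder maps under Pfaffian constraints*, arXiv:2607.03667.

[Sh] M. Shub, *Endomorphisms of compact differentiable manifolds*, Amer. J. Math. 91 (1969), 175–199.

[WY] S. Wenger, R. Young, *Constructing Hölder maps to Carnot groups*, arXiv:1810.02700.

[Z] R. Züst, *Some results on maps that factor through a tree*, Anal. Geom. Metr. Spaces 3 (2015), 73–92.
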